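# Hilbert's tenth problem for algebraic extensions of finite genus in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be an algebraic extension of $k(t)$, where $k$ is any field of characteristic $p>0$, and suppose that the genus of its finite separable subextensions grows at most linearly with the degree. We prove that Hilbert's tenth problem for $K$, with coefficients in $\mathbb F_p[t]$, is undecidable, and that the first-order theory of $K$ without parameters is undecidable. If the extension is separable, $\mathbb F_p[t]$ is Diophantine in $K$. This covers all tame extensions ramified at finitely many places. It also settles Hilbert's tenth problem for all function fields of positive characteristic.

## 1. Introduction

Throughout, $p$ is any prime. *Diophantine* means definable by a positive existential formula in the language of rings with a constant for $t$. Over a field, such formulas may use inverses and inequations. *Hilbert's tenth problem* (H10) asks for an algorithm deciding the solvability of finite systems of polynomial equations.

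### Previous results

Martínez-Ranero, Salcedo and Utreras [MSU] proved that the first-order theory of $\mathbb F_{p^a}(t^{r^{-\infty}})$ is undecidable when $p$ is odd, $r\equiv3\pmod 4$ is prime, and $p$ is a quadratic residue modulo $r$.

Shlapentokh and Springer [SS] proved first-order undecidability for $\ell$-bounded extensions of $\mathbb F_p(t)$ that have infinitely many constants, or an inert or totally ramified prime. Their hypothesis restricts the powers of a prime $\ell$ in local degrees, and fails for fields containing $\overline{\mathbb F}_p$.

H10 is undecidable for $\mathbb F_{p^a}(t)$ by Pheidas [Ph2] and Videla [Vi]. Eisenträger–Shlapentokh [ES] and Daans [Da] extended this to function fields not containing $\overline{\mathbb F}_p$. The paper [ES] also treats transcendence degree at least two over algebraically closed fields. Two recent preprints go further.

* Pasten and Vidaux [PV] show that $\mathbb F_{p^a}[t]$ and all computably enumerable sets are Diophantine, with parameters, in global function fields with constant field $\mathbb F_{p^a}$, provided $p^a\equiv3\pmod4$. They ask what happens over $\overline{\mathbb F}_p$.
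* Fehm [Fe], using a companion paper, defines $k[u]$ in $k(t)$ existentially and uniformly in $u$, for $k$ algebraic over $\mathbb F_p$. He deduces that H10 is undecidable for every *rational* function field of characteristic $p$, and without parameters for $\mathbb F_{p^a}(t)$.

Fehm's formula passes to directed unions of rational function fields. It therefore already gives existential undecidability for the fields of [MSU], which are towers of genus zero. We treat towers whose genus is unbounded.

### New results

**Definition.** Let $K$ be a field of characteristic $p$ and let $t\in K$. The pair $(K,t)$ has *finite genus* if $K$ lies in the algebraic closure of a rational function field $\Omega(t)$, with $\Omega$ algebraically closed, and
$$\sup_L\ \frac{g(L)-1}{[L:\Omega(t)]}<\infty. \tag{1}$$
Here $L$ runs over the finite separable extensions of $\Omega(t)$ in $K\Omega$. The pair is *separable* if moreover $K\subseteq\Omega(t)^{\rm sep}$.

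For $K$ algebraic over $k(t)$ one takes $\Omega=\bar k$. The ratio in (1) is nondecreasing in $L$, so it can be checked along a tower.

**Theorem A.** *Let $(K,t)$ have finite genus.*

1. *H10 for $K$ with coefficients in $\mathbb F_p[t]$ is undecidable.*
2. *The first-order theory of $K$ in the language of rings without parameters is undecidable.*

**Theorem B.** *Let $(K,t)$ be separable of finite genus, and put $k_0=K\cap\overline{\mathbb F}_p$. Then $\mathbb F_p[t]$ and $k_0[t]$ are Diophantine in $K$, by formulas depending only on $p$ and a bound for (1). Every computably enumerable subset of $\mathbb F_p(t)^m$ is Diophantine in $K$.*

The *gonality* of a function field is the least degree of a nonconstant element.

**Theorem C.** *Let $K$ be a directed union of global function fields with the same finite constant field and with bounded ratio of genus to gonality. Then H10 for $K$ with coefficients in $\mathbb F_p$ is undecidable.*

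Here are the main cases.

* **Tame extensions.** By Riemann–Hurwitz, (1) holds if all the fields $L$ are tamely ramified and unramified outside a fixed finite set. So Theorem A applies to $k(f_1^{1/n},\dots,f_m^{1/n}:n\ge1)$ for any $f_i\in k(t)$, and to every subfield containing $t$. This includes the fields of [MSU] for all $p$ and $r$. Theorems A and B apply to the maximal tame extension of $\overline{\mathbb F}_p(t)$ unramified outside $0,1,\infty$.
* **Unramified extensions.** Theorems A and B apply to the maximal unramified extension of any finite separable extension of $\overline{\mathbb F}_p(t)$.
* **All function fields.** Let $K/k$ be finitely generated and let $t\in K$ be transcendental over $k$. Extend $t$ to a transcendence basis $t,t_2,\dots,t_n$ and take $\Omega=\overline{k(t_2,\dots,t_n)}$. Then Theorem A applies. This removes the restriction on constants in [Da], and includes curves of positive genus over algebraically closed fields.
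* **Global function fields and good towers.** Theorem C applies to every global function field. It also applies to every asymptotically good tower over a finite field $\mathbb F$. There the number of rational places is at least a fixed positive multiple of the genus, and at most $|\mathbb F|+1$ times the gonality.
* **The results of [PV].** Taking coordinates in a basis over $\mathbb F_p(t)$, Theorem B shows that computably enumerable sets are Diophantine, with parameters, in *every* global function field. It also shows that $\overline{\mathbb F}_p[t]$ and $\overline{\mathbb F}_p(t)$ are Diophantine in every finite separable extension of $\overline{\mathbb F}_p(t)$.

The coefficient $t$ cannot be dropped from Theorem A(1) when $K\supseteq\overline{\mathbb F}_p$, by the Nullstellensatz. We do not prove Theorem B for perfect fields, where [Fe] gives the genus-zero case. The first-order results of [SS] include fields of infinite genus, which we do not treat.

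### Sources of the methods

Lemma 2 is Pasten's argument for Frobenius orbits [Pa], in the Artin–Schreier form used in [Da]. We observe that only the ratio of genus to degree matters.

Diophantine height bounds are central in [PV] and [Fe], following OpenAI's work on $\mathbb Q$ [O]. Those papers obtain the necessary rational points from Selmer groups. We use explicit points instead, in the spirit of [CUV]. The congruence that encodes multiplication goes back to Pheidas [Ph1].

The additive equations of Section 5 are inspired by the genus-changing curves of Abramovich and Voloch [AV]. Section 6 uses an auxiliary function in the manner of Stepanov and Stöhr–Voloch [SV]. No result of [Fe], [PV] or [O] is used.

## 2. Notation

Fix an integer $\gamma\ge2$ and an even power $q=p^{2a}$ with $q\ge100\gamma$.

A *$\gamma$-pair* $(L,t)$ is a finite separable extension $L/\Omega(t)$, with $\Omega$ algebraically closed of characteristic $p$, whose degree $d$, genus $g$ and different $\mathfrak D=\sum d_PP$ satisfy
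$$\deg\mathfrak D=2g-2+2d\le\gamma d.$$
Write $L^{\rm perf}=\bigcup_jL^{1/p^j}$. If $(K,t)$ has finite genus, there is a $\gamma$ such that each finite subset of $K$ lies in $L^{\rm perf}$ for some $\gamma$-pair $(L,t)$. In the separable case it lies in $L$. All formulas below depend only on $p$ and $q$.

From now on $(L,t)$ is a $\gamma$-pair. For $x\in L$, let $(x)_\infty$ be its pole divisor and put $\deg x=\deg(x)_\infty$. Each normalized valuation $v_P$ extends uniquely to $L^{\rm perf}$, with values in $\mathbb Z[1/p]$.

Each $x\in L^{\rm perf}\setminus\Omega$ has a unique *separating twist* $x^{p^j}\in L\setminus L^p$, with $j\in\mathbb Z$. Write $\deg_sx$ for its degree. This is at least the number of distinct poles of $x$.

A place $P$ is *good* if $t$ is regular at $P$ and $t-t(P)$ is a uniformizer.

**Lemma 1.** *If $A\subset\Omega$ is finite, at least $(|A|-2\gamma)d$ good places satisfy $t(P)\in A$. If $x\in L\setminus L^p$, then $x^q-x$ has at least $(q-4)\deg x-2\gamma d$ simple zeros.*

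*Proof.* In a separable cover, a point of ramification index $e\ge2$ contributes at least $e-1\ge e/2$ to the different. So the ramified points, counted with multiplicity, number at most twice the degree of the different. For $t$ that degree is at most $\gamma d$. For $x$ it is $2g-2+2\deg x\le\gamma d+2\deg x$. ∎

Put $\wp(u)=u^p-u$, and let $L_P$ be the completion at $P$. We often use that $x\equiv x^p$ modulo the image of $\wp$, and that
$$\text{an element of $L_P$ with a simple pole is not in }\wp(L_P^{\rm perf}). \tag{2}$$
Indeed, a preimage would be separable over $L_P$, hence in $L_P$, and the pole order would be divisible by $p$.

## 3. Frobenius is Diophantine

Let $\mathsf F(x,y)$ be the conjunction, over the monic irreducible factors $f\in\mathbb F_p[X]$ of $X^q-X$, of
$$\exists u\quad f(x)-f(y)=f(x)f(y)\,\wp(u).$$
If $y=x^{p^n}$ with $n\in\mathbb Z$, then $\mathsf F(x,y)$ holds in $\mathbb F_p(x,y)$. Indeed, either $f(x)=f(y)=0$, or $1/f(y)$ is a Frobenius twist of $1/f(x)$.

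**Lemma 2.** *If $L^{\rm perf}\models\mathsf F(x,y)$, with $x$ nonconstant and $\deg_sx\ge d$, then $y=x^{p^n}$ for some $n\in\mathbb Z$.*

*Proof.* Each $f(x)$ is nonzero, hence so is each $f(y)$, and $1/f(y)-1/f(x)\in\wp(L^{\rm perf})$. This condition is unchanged by twisting $x$ or $y$. So we may assume that $x\in L\setminus L^p$, and that $y\in L\setminus L^p$ or $y\in\Omega$. Suppose $x\ne y$.

Let $z\in\{x,y\}$ have the larger degree $N\ge d$, and let $P$ be a simple zero of $z^q-z$. Apply (2) with $f$ the minimal polynomial of $z(P)$. It shows that both $f(x)$ and $f(y)$ vanish at $P$. Thus $x(P)$ and $y(P)$ are conjugate elements of $\mathbb F_{p^{2a}}$, and $P$ is a zero of one of
$$x-y^{p^j},\qquad y-x^{p^j}\qquad(0\le j\le a).$$
These functions are nonzero. Together they have at most $2N\sum_{j=0}^a(p^j+1)\le6\sqrt q\,N$ zeros. Lemma 1 now gives $q\le4+2\gamma+6\sqrt q$, contrary to the choice of $q$. ∎

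**Proposition 3.** *There is a positive existential formula $\mathsf{Fr}(z,z',T)$ with the following properties. If $L^{\rm perf}\models\mathsf{Fr}(z,z',T)$, then*
$$T=t^{p^n}\quad\text{and}\quad z'=z^{p^n}\quad\text{for some }n\in\mathbb Z.$$
*Conversely, every such triple satisfies $\mathsf{Fr}$ in $\mathbb F_p(t,z,z',T)$.*

*Proof.* The formula requires $\mathsf F(t,T)$, and requires that either $z=z'\in\{0,1\}$ or
$$\mathsf F\Big(\mu(z)+\frac1{t^q-t},\ \mu(z')+\frac1{T^q-T}\Big)\quad\text{for each }\mu(X)\in\Big\{X,\frac1X,\frac1{X-1}\Big\}.$$
The converse assertion is clear.

Suppose the formula holds. Lemma 2 gives $T=t^{p^n}$, and we may assume the second alternative holds. Put $\beta=1/(t^q-t)$. By Lemma 1 it has at least $3d$ simple poles.

At any place, at most one $\mu(z)$ and at most one $\mu(z')$ has a pole. Hence, for some $\mu$, both $\mu(z)$ and $\mu(z')$ are regular at $d$ or more of the simple poles of $\beta$. Then $\deg_s(\mu(z)+\beta)\ge d$, so Lemma 2 gives
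$$\mu(z')+\beta^{p^n}=(\mu(z)+\beta)^{p^m}.$$
Comparing valuations at one of these places gives $m=n$. Therefore $z'=z^{p^n}$. ∎

We may therefore quantify existentially over *exponents* $E=p^n$, represented by $t^E$, and use $z^E$ in formulas. We may also multiply exponents, since $t^{EE'}=(t^E)^{E'}$. In the separable case only $n\ge0$ occurs, so we may express $E\ge E'$ as well.

**Proof of Theorem A(2).** The set $I=\{n\in\mathbb Z:t^{p^n}\in K\}$ is either $\mathbb Z$ or of the form $\{n\ge-\nu\}$. In the second case we restrict to $\mathbb N$ by requiring $t^{p^n}$ to be a $p^\nu$-th power. So we interpret $\mathbb Z$ or $\mathbb N$, with $1$ and addition. Moreover,
$$m\mid n\iff\exists u\in K^\times\quad u^{p^m-1}=(t^q-t)^{p^n-1}.$$
For the forward direction take a power of $t^q-t$. For the converse, the valuation at a good place above $\mathbb F_q$ shows that $p^m-1$ divides $p^n-1$ in $\mathbb Z[1/p]$.

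As in [R], divisibility defines squaring. In $\mathbb Z$, we have $z=x^2$ exactly when $z+x$ is a least common multiple of $x,x+1$ and $z-x$ is one of $x,x-1$. In $\mathbb N$ the first condition suffices. Thus $K$ interprets $(\mathbb N,+,\cdot)$ with parameter $t$.

To remove the parameter, let $\chi(u)$ say that the same formulas with parameter $u$ interpret a model of Robinson's finitely axiomatized arithmetic $\mathsf Q$. The arithmetic sentences true in all these models form a consistent theory containing $\mathsf Q$. This theory is undecidable [TMR], and it reduces to the theory of $K$ by $\sigma\mapsto\forall u\,(\chi(u)\to\sigma^u)$. ∎

## 4. A height bound and Hilbert's tenth problem

Let $\mathsf A(y,T)$ say that $T\ne t$ and that there are an element $u$ and commuting $2p\times2p$ matrices $X,Y$ with
$$(Y^p-Y)(T-X)(t-X)=t-T,\qquad \frac1{y^q-y}+\operatorname{tr}\big((t-X)^{-1}\big)=\wp(u). \tag{3}$$
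Scalars are identified with scalar matrices. The first equation makes $t-X$ and $T-X$ invertible, and says that
$$Y^p-Y=(T-X)^{-1}-(t-X)^{-1}. \tag{4}$$

**Lemma 4.** *Let $y\in\mathbb F_p[t]$ have derivative $1$, and suppose $y^q-y$ splits over $\mathbb F_{p^n}$, where $n\ge1$. Then $\mathbb F_p(t)\models\mathsf A(y,t^{p^n})$.*

*Proof.* Put $F=\mathbb F_p(t)$ and $T=t^{p^n}$. The first equation of (3), in scalar variables, defines a curve $\mathcal C\subset\mathbb P^1\times\mathbb P^1$ over $F$ of bidegree $(2,p)$.

The curve is smooth. Where $Y\neq\infty$, the partial derivative in $Y$ is nonzero. At the remaining points $P_t=(t,\infty)$ and $(T,\infty)$, the partial derivative in $X$ is nonzero. So $\mathcal C$ is geometrically integral of genus $p-1$, and $W=1/Y$ is a uniformizer at $P_t$.

The function $\psi=1/(t-X)$ has its only pole at $P_t$, and vanishes at the rational point $O=(\infty,0)$. Extend it additively to divisors avoiding $P_t$, summing over geometric points.

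For $\alpha\in\mathbb F_{p^n}$ we have $T-\alpha=(t-\alpha)^{p^n}$. Hence
$$P_\alpha=\Big(\alpha,\ \sum_{i=0}^{n-1}(t-\alpha)^{-p^i}\Big)$$
lies on $\mathcal C$. The polynomial $G=y^q-y$ has derivative $-1$. The divisor $\mathfrak b=\sum_{G(\alpha)=0}P_\alpha$ is defined over $F$, and
$$\psi(\mathfrak b)=G'/G=-1/G.$$

A divisor class of degree $2p$ on $\mathcal C$ has no base points, and $F$ is infinite. So there are $f\in F(\mathcal C)^\times$ and an effective $F$-divisor $\mathfrak a$ of degree $2p$, supported in the affine part, with
$$\operatorname{div}f=\mathfrak a-\mathfrak b-(2p-\deg\mathfrak b)O.$$
The function $f$ is a unit at $P_t$, so it has an expansion $f=c\prod_{i\ge1}(1-a_iW^i)$ with $c,a_i\in F$. The coefficients of $W$ and $W^p$ in $Wf'/f$ are $-a_1$ and $-a_1^p$. The residue theorem for $\psi\,df/f$, together with (4), gives
$$\psi(\mathfrak a)-\psi(\mathfrak b)=\operatorname{Res}_{P_t}\Big((W^{-p}-W^{-1})\frac{df}f\Big)=\wp(-a_1).$$

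Now take for $X,Y$ the matrices of multiplication by the two coordinates on the $2p$-dimensional coordinate algebra of $\mathfrak a$. The trace of $(t-X)^{-1}$ is $\psi(\mathfrak a)$, so (3) holds. ∎

**Lemma 5.** *If $L^{\rm perf}\models\mathsf A(y,t^{p^n})$ with $n\in\mathbb Z$ and $y\notin\Omega$, then $\deg_sy\le p^{|n|}d$.*

*Proof.* Put $T=t^{p^n}$, so that $n\ne0$. Let $P$ be a place with $v_P(T-t)\le0$, and put $F=L_P^{\rm perf}$. We claim that $1/(y^q-y)\in\wp(F)$.

The composition factors of the $F[X,Y]$-module $F^{2p}$ are finite extensions $F'/F$, on which $X,Y$ act as elements $\xi,\eta$. The trace in (3) is the sum of the corresponding elements $\operatorname{Tr}_{F'/F}(1/(t-\xi))$.

Since $v_P(T-t)\le0$, at least one of $1/(t-\xi)$ and $1/(T-\xi)$ is integral. That element lies in $\wp(F')$ by Hensel's lemma, as the residue field is $\Omega$. By (4), both lie in $\wp(F')$. The trace commutes with $\wp$, and the claim follows.

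Let $y_0$ be the separating twist of $y$. By the claim and (2), every simple zero of $y_0^q-y_0$ is a zero of $T-t$. There are at most $p^{|n|}d$ such places. Lemma 1 gives $(q-4)\deg y_0\le(p^{|n|}+2\gamma)d$, which implies the bound. ∎

Define
$$\mathsf H(z,T):\qquad\mathsf A(z^p+t,T)\ \wedge\ \mathsf A(z^p+t+t^p,T).$$
By Lemma 4, each $z\in\mathbb F_p[t]$ satisfies $\mathsf H(z,t^{p^n})$ in $\mathbb F_p(t)$ for all sufficiently divisible $n\ge1$. The next lemma bounds both the degree and the inseparability of an arbitrary solution.

**Lemma 6.** *Suppose $L^{\rm perf}\models\mathsf H(z,t^{p^n})$, and put $C=p^{|n|}$. There is a power $J$ of $p$ with*
$$1\le J\le3pC,\qquad z^J\in L,\qquad\deg z^J\le3pCd.$$

*Proof.* Put $y_1=z^p+t$ and $y_2=y_1+t^p$. Let $j$ be the least integer for which both $w_i=y_i^{p^j}$ lie in $L$. Since $w_2-w_1=t^{p^{j+1}}$, it exists and $j\ge-1$. At least one $w_i$ is not in $L^p$, and that one has degree at most $Cd$ by Lemma 5.

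If $j\ge0$, the difference $w_2-w_1$ lies in $L^p$, so neither $w_i$ does. Then $p^{j+1}d\le2Cd$. Thus in all cases $J=p^{j+2}\le2pC$. Finally,
$$z^J=w_1^p-t^{J/p}=w_2^p-t^{J/p}-t^J,$$
so $z^J\in L$ and $\deg z^J\le pCd+Jd\le3pCd$. ∎

**Theorem 7.** *From $f\in\mathbb Z[x_1,\dots,x_l]$ one can compute a positive existential ring formula $\phi_f(t)$ such that:*

1. *if $f$ has an integer zero, then $\mathbb F_p(t)\models\phi_f(t)$;*
2. *if $L^{\rm perf}\models\phi_f(t)$ for some $\gamma$-pair $(L,t)$, then $f$ has an integer zero.*

*Proof.* **Step 1: passing to $\mathbb Z[1/p]$.** The ring $\mathbb Z_{(p)}$ is Diophantine in $\mathbb Q$ ([R]; see [Sh, Chapter 4]). Add to $f=0$ the equations expressing $x_i\in\mathbb Z_{(p)}$. Write each auxiliary rational variable as a fraction and clear denominators.

For each denominator $b$, add an equation $bc=(\ell u-1)(\ell'u-1)$ in new variables $c,u$, where $\ell,\ell'$ are fixed distinct primes different from $p$. By the Chinese remainder theorem it is solvable in $\mathbb Z$ for every integer $b\ne0$. It is not solvable in $\mathbb Z[1/p]$ for $b=0$.

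Write each variable as a difference of two variables, move negative terms to the other side, and name all subterms. This yields a system $\Sigma$ in variables $e_1,\dots,e_m$, with equations of the forms
$$e_i=1,\qquad e_i+e_j=e_k,\qquad e_ie_j=e_k.$$
If $f$ has an integer zero, $\Sigma$ is solvable in $\mathbb N$. If $\Sigma$ is solvable in $\mathbb Z[1/p]$, then $f$ has a zero in $\mathbb Z[1/p]\cap\mathbb Z_{(p)}=\mathbb Z$.

**Step 2: the formula.** Put $\varpi=t^q-t$, and choose $\kappa$ with $2^{\kappa-3}>162m^2p^3+1$. The formula $\phi_f$ asserts that there are an exponent $Q\ne1$ and nonzero elements $z_1,\dots,z_m$, each satisfying $\mathsf H(z_i,t^Q)$, such that the following hold with $R=Q^\kappa$.

* For each equation $e_i=1$, we have $z_i=\varpi$.
* For each equation $e_i+e_j=e_k$, we have $z_iz_j=z_k$.
* For each equation $e_ie_j=e_k$, there are an exponent $S$ and nonzero $w,w'$ with
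$$\varpi^{S-1}=z_i^{R-1}w^{(R-1)^2},\qquad z_j^{S-1}=z_k^{R-1}(w')^{(R-1)^2}. \tag{5}$$

This is positive existential by Proposition 3.

**Step 3: proof of (1).** Given a solution of $\Sigma$ in $\mathbb N$, take $z_i=\varpi^{e_i}$ and $Q=p^n$ with $n$ sufficiently divisible. In (5) take $S=R^{e_i}$. Since $S-1\equiv e_i(R-1)\pmod{(R-1)^2}$, suitable integer powers of $\varpi$ serve as $w,w'$.

**Step 4: proof of (2).** Write $Q=p^n$, and put $C=p^{|n|}\ge2$ and $B=3pC$. Choose $J_i\le B$ for $z_i$ by Lemma 6. Then $\sum_P|v_P(z_i^{J_i})|\le2Bd$.

There are at least $d$ good places above $\mathbb F_q$. By averaging, one of them, $P$, satisfies $|v_P(z_i^{J_i})|\le2mB$ for all $i$. Put $e_i=v_P(z_i)\in\mathbb Z[1/p]$. Since $v_P(\varpi)=1$, the equations of the first two forms hold.

Taking valuations in (5) and eliminating $S$ gives
$$e_ie_j-e_k\in(R-1)\,\mathbb Z[1/p]=(C^\kappa-1)\,\mathbb Z[1/p].$$
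So the integer $J_iJ_jJ_k(e_ie_j-e_k)$ is divisible by $C^\kappa-1$. Its absolute value is at most
$$4m^2B^3+2mB^3\le162m^2p^3C^3<C^\kappa-1.$$
Hence it is zero, and the $e_i$ solve $\Sigma$. ∎

**Proof of Theorem A(1).** By Theorem 7, $K\models\phi_f(t)$ if and only if $f$ has an integer zero. The latter problem is undecidable [M]. ∎

**Proof of Theorem C.** Write $K=\bigcup K_i$, with constant field $\mathbb F$ and $g(K_i)\le c\cdot\operatorname{gon}(K_i)$ for an integer $c\geq 0$. Take $\gamma=2c+2$, and consider the sentence without parameters
$$\exists t\ \big(t^{|\mathbb F|}\ne t\ \wedge\ \phi_f(t)\big).$$
It holds in $K$ if $f$ has an integer zero.

Conversely, if it holds in $K$, it holds in some $K_i$. Write $t=t_0^{p^j}$ with $t_0\in K_i\setminus K_i^p$, and put $L=(K_i\overline{\mathbb F}_p)^{p^j}$. Then $L/\overline{\mathbb F}_p(t)$ is separable, of genus $g(K_i)$ and degree $[K_i:\mathbb F(t_0)]\ge\operatorname{gon}(K_i)$. So $(L,t)$ is a $\gamma$-pair with $K_i\subset L^{\rm perf}$. By Theorem 7, $f$ has an integer zero. ∎

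## 5. Additive equations that force integrality

We turn to Theorem B. We construct a system of additive equations that every polynomial satisfies, and whose solutions have no poles at good places.

For $r\in\{2,3\}$, define
$$\mathsf M_r(y,z;c):\qquad\exists u_0,\dots,u_{r-1}\quad\sum_{j<r}t^ju_j^q+t^rz^q=y+\sum_{j<r}c^ju_j.$$
For fixed $c$, the pairs $(y,z)$ satisfying it form an additive group.

**Lemma 8.** *Let $N=q^n$, and let $0\le m<N$ have all base-$q$ digits less than $r$. In any field containing $\mathbb F_p(t)$, for all $w$ and all $h\neq0$,*
$$\mathsf M_r\big(t^{m+rN}w^{qN},\ h^mw;\ h^N\big)\quad\text{holds.}$$

*Proof.* Write $m=\sum_{i<n}a_iq^i$ and $c=h^N$. Put
$$y_i=t^{\lfloor m/q^i\rfloor+rq^{n-i}}\big(h^{m\bmod q^i}w\big)^{q^{n+1-i}}\qquad(0\le i\le n),$$
$$z_i=t^{\lfloor m/q^{i+1}\rfloor+rq^{n-i-1}}\big(h^{m\bmod q^i}w\big)^{q^{n-i}}\qquad(0\le i<n).$$
Then $y_i=t^{a_i}z_i^q$ and $y_{i+1}=c^{a_i}z_i$. With $u_j=\sum_{i:\,a_i=j}z_i$, telescoping gives
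$$\sum_{j<r}(t^ju_j^q-c^ju_j)=y_0-y_n=t^{m+rN}w^{qN}-t^r(h^mw)^q.\qquad∎$$

For a power $N\ge1$ of $q$, put
$$s=q-1,\qquad Q=qN,\qquad H=H(N)=NQ^s,\qquad c_j=t^{NQ^{s-j}}\quad(0\le j\le s).$$
Note that $H\ge q\ge100\gamma$. Let $\mathsf B_N(x)$ say that there are $x_0,\dots,x_s$ with $x_s=x$ and
$$\mathsf M_3(c_0^3x_0,\,x_0;\,c_0)\ \wedge\ \bigwedge_{j=1}^s\mathsf M_2(x_{j-1},\,x_j;\,c_j).$$
The number of equations does not depend on $N$. By Proposition 3, this is a Diophantine relation between $x$ and $t^N$.

**Lemma 9.** *Let $F_0$ be a subfield of $\mathbb F_Q$. Every $x\in F_0[t]$ of polynomial degree less than $N$ satisfies $\mathsf B_N(x)$ in $F_0(t)$.*

*Proof.* By additivity we may take $x=\alpha t^e$, with $\alpha\in F_0$ and $0\le e<N$. Write $e=m_1+\dots+m_s$, where each $m_i<N$ has base-$q$ digits in $\{0,1\}$. Put $x_j=\alpha t^{e_j}$, where
$$e_j=\sum_{i=j+1}^s(m_i+2N)Q^{i-j-1}+(m_1+\dots+m_j)Q^{s-j}.$$
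Then $x_s=x$.

For $j\ge1$, put $f_j=e_j-m_jQ^{s-j}$, so that $e_{j-1}=m_j+2N+Qf_j$. Apply Lemma 8 with $r=2$, $m=m_j$, $h=t^{Q^{s-j}}$ and $w=\alpha t^{f_j}$. Since $\alpha^Q=\alpha$, it gives $\mathsf M_2(x_{j-1},x_j;c_j)$.

Finally, $e_0<H$ has digits in $\{0,1,2\}$, and $\alpha^{qH}=\alpha$ because $qH=Q^{s+1}$. Apply Lemma 8 with $H$ in place of $N$ and with $r=3$, $m=e_0$, $h=t$, $w=\alpha$. It gives $\mathsf M_3(c_0^3x_0,x_0;c_0)$. ∎

To control arbitrary solutions we use Hasse derivatives. By Hensel's lemma there is a unique $\Omega$-algebra homomorphism $\theta:L\to L[[Z]]$ with $\theta(w)\equiv w\pmod Z$ and $\theta(t)=t+Z$. It is also unique among such homomorphisms into $L_P[[Z]]$. Write $\theta(w)=\sum_i(D_iw)Z^i$.

At a good place, with $\pi=t-t(P)$ and $w$ expanded as a series in $\pi$, we have $\theta(w)=w(\pi+Z)$. In particular, the $D_i$ preserve regularity there.

**Lemma 10.** *At every place, $v_P(D_iw)\ge v_P(w)-i(2d_P+1)$. Consequently,*
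$$(D_iw)_\infty\le(i+1)(w)_\infty+3i\,\mathfrak D+i\,(t)_\infty. \tag{6}$$

*Proof.* Let $\pi$ be a uniformizer, $\mathcal O=\Omega[[\pi]]$, and $e=\max(0,-v_P(t))$. The substitution $\pi\mapsto\pi(1+\pi^{d_P}X)$ defines a homomorphism $w\mapsto\tilde w$ from $L_P$ to $L_P[[X]]$, with $\tilde w\in\pi^{v_P(w)}\mathcal O[[X]]$.

Since $v_P(dt)=d_P-2e$, the coefficient of $X$ in $\tilde t$ has valuation $\lambda=2d_P+1-2e$. The higher coefficients have valuation at least $2d_P+1$ if $e=0$, and at least $2d_P-e$ if $e\ge1$. Both bounds are at least $\lambda$. So
$$\tilde t=t+\pi^\lambda G(X),$$
where $G\in X\mathcal O[[X]]$ has a compositional inverse over $\mathcal O$.

By uniqueness, $\theta(w)=\tilde w\big(G^{-1}(Z/\pi^\lambda)\big)$. Hence $v_P(D_iw)\ge v_P(w)-i\lambda$, which proves the first assertion. This gives (6) at ramified places and at poles of $w$ or $t$. At every other place $D_iw$ is regular. ∎

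**Lemma 11.** *Suppose $L\models\mathsf B_N(x)$. Then $x$ is regular at every good place, and $\deg x\le Hd$. If $x\in\Omega(t)$, then $x\in\Omega[t]$.*

*Proof.* Fix a place $P$ and put $e=\max(0,-v_P(t))$. Let $\mu\ge0$ be the largest pole order at $P$ among all unknowns of the system, including the $x_j$.

Each equation has a left side $w=\sum_{j\le r}t^ju_j^q$ with $r\le3$, where $u_r$ denotes the variable $z$. Every unknown occurs in some left side. Each right side is a sum of unknowns multiplied by powers $t^i$ with $0\le i\le3H$. So $v_P(w)\ge-\mu-3He$.

Since $\theta(u_j^q)\equiv u_j^q\pmod{Z^q}$ and $r<q$, we have the polynomial identity
$$\sum_{j\le r}u_j^qY^j=\sum_{i\le r}(D_iw)(Y-t)^i.$$
Comparing coefficients and using Lemma 10 gives
$$q\mu\le\mu+3He+3e+3(2d_P+1).$$
If $e=d_P=0$, this forces $\mu=0$, because $\mu$ is an integer. Otherwise it gives $(q-1)\mu\le9(He+d_P)$. Therefore
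$$(x)_\infty\le\frac9{q-1}\big(H(t)_\infty+\mathfrak D\big),$$
which proves the first two assertions.

If $x\in\Omega(t)$ had a pole at a finite point, its poles in $L$ above that point would have total order at least $d$. The bound allows at most $9\gamma d/(q-1)<d$. ∎

## 6. A rationality criterion

For a power $S>1$ of $p$, say that $x\in L$ *preserves* $\mathbb F_S$ if $x$ is regular, with value in $\mathbb F_S$, at every good place $P$ with $t(P)\in\mathbb F_S$. The threshold in the next proposition is independent of $d$, which is what allows infinite extensions.

**Proposition 12.** *Let $H\ge\gamma$ be an integer, and let $x\in L$ satisfy $\deg x\le Hd$. Let $E>1$ and $R>46H^3$ be powers of $p$. If $x$ preserves $\mathbb F_R$ and $\mathbb F_{ER}$, then $x\in\mathbb F_E(t)$.*

*Proof.* Write $\mathcal L(\Delta)$ for the Riemann–Roch space of a divisor $\Delta$.

**Step 1: a Padé approximant.** By (6), the functions $D_ix$ with $i\le2H$ lie in $\mathcal L(\Delta)$, where
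$$\Delta=(2H+1)(x)_\infty+6H\mathfrak D+2H(t)_\infty,\qquad\deg\Delta\le11H^2d.$$
We choose $A,B\in L[Z]$ of degree at most $H$, with $B\ne0$ and
$$B(Z)\,\theta(x)\equiv A(Z)\pmod{Z^{2H+1}}. \tag{7}$$
This imposes $H$ homogeneous linear equations on the $H+1$ coefficients of $B$. By Cramer's rule there is a nonzero solution in $\mathcal L(H\Delta)$. All coefficients of $A$ and $B$ then lie in $\mathcal L((H+1)\Delta)$, and $\deg((H+1)\Delta)\le22H^3d$.

**Step 2: an exact identity.** For $S\in\{R,ER\}$, put
$$G_S=B(t^S-t)\,x^S-A(t^S-t).$$
Let $P$ be a good place with $t(P)\in\mathbb F_S$, and put $\pi=t-t(P)$. All coefficients in (7) are regular at $P$, and $t^S-t=\pi^S-\pi$. Substituting this for $Z$ in $\theta(x)=x(\pi+Z)$ gives
$$x(\pi^S)\equiv x(P)=x(P)^S\equiv x^S\pmod{\pi^S}.$$
By (7), $v_P(G_S)\ge2H+1$.

If $G_S\ne0$, Lemma 1 shows that its divisor of zeros has degree at least
$$(2H+1)(S-2\gamma)d\ge(2HS+S-6H^2)d.$$
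Its pole divisor is bounded by $(H+1)\Delta+HS(t)_\infty+S(x)_\infty$, which has degree at most $(22H^3+2HS)d$. This is impossible, since $S>28H^3$. So $G_S=0$.

Put $A_1(Y)=A(Y-t)$ and $B_1(Y)=B(Y-t)$. Their coefficients lie in $\mathcal L(\Delta_1)$, where $\Delta_1=(H+1)\Delta+H(t)_\infty$ has degree at most $23H^3d$. We have shown that
$$B_1(t^S)\,x^S=A_1(t^S)\qquad(S=R,\ ER). \tag{8}$$

**Step 3: descent of the coefficients.** We use the following observation. If a nonzero polynomial with coefficients in $\mathcal L(\Gamma)$ has a root $y\in L$, then $\deg y\le\deg\Gamma$. Indeed, if $b$ is its leading coefficient, the ultrametric inequality at the poles of $y$ gives $\operatorname{div}b+\Gamma\ge(y)_\infty$.

In particular, $B_1(t^R)\ne0$.

Let a superscript $(E)$ denote raising all coefficients to the power $E$. Raise (8) for $S=R$ to the power $E$, and compare it with (8) for $S=ER$. This shows that $t^{ER}$ is a root of
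$$A_1B_1^{(E)}-A_1^{(E)}B_1.$$
The coefficients of this polynomial lie in $\mathcal L((E+1)\Delta_1)$, and $ER>23(E+1)H^3$. By the observation, the polynomial is zero.

Thus $\rho=A_1/B_1\in L(Y)$ satisfies $\rho^{(E)}=\rho$. Writing $\rho$ in lowest terms with monic denominator shows that $\rho\in\mathbb F_E(Y)$. By (8), $x^R=\rho(t^R)$. This is the $R$-th power of an element of $\mathbb F_E(t)$, so $x\in\mathbb F_E(t)$. ∎

**Proof of Theorem B.** For an exponent $E>1$, let $\mathsf P(x,E)$ say that there are powers $N,N'$ of $q$, a power $R\ge H(N)^4$ of $p$, and elements $y_1,y_2$ such that
$$\mathsf B_N(x),\qquad\mathsf B_{N'}(y_1),\qquad\mathsf B_{N'}(y_2),$$
$$x^R-x=(t^R-t)\,y_1,\qquad x^{ER}-x=(t^{ER}-t)\,y_2.$$
This is Diophantine by Proposition 3. We claim that
$$K\models\mathsf P(x,E)\iff x\in F_0[t],\qquad\text{where }F_0=K\cap\mathbb F_E.$$

Let $x\in F_0[t]$. Choose $N$ large with $qN$ a power of $E$, and let $R\ge H(N)^4$ be a power of $E$. For $S=R,ER$ we have $x^S=x(t^S)$, so $y_1,y_2\in F_0[t]$. Choose $N'$ large with $qN'$ a power of $E$. Lemma 9 gives the three conditions $\mathsf B$.

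Conversely, suppose $K\models\mathsf P(x,E)$. Choose a $\gamma$-pair $(L,t)$ with $L$ containing $x$ and all witnesses. By Lemma 11, $\deg x\le H(N)d$, and $x,y_1,y_2$ are regular at all good places. The last two equations then show that $x$ preserves $\mathbb F_R$ and $\mathbb F_{ER}$.

Proposition 12 gives $x\in\mathbb F_E(t)$, and Lemma 11 gives $x\in\mathbb F_E[t]$. By Galois theory for $\mathbb F_E(t)/\mathbb F_p(t)$, we have $K\cap\mathbb F_E(t)=F_0(t)$. This proves the claim.

Taking $E=p$ defines $\mathbb F_p[t]$, and quantifying over $E$ defines $k_0[t]$.

Finally, Demeyer [De] proved that every computably enumerable subset of $\mathbb F_p[t]^m$ is Diophantine over $\mathbb F_p[t]$. Relativizing to our definition of $\mathbb F_p[t]$, and writing rational functions as fractions, proves the last assertion. ∎
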